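# Partial regularity at infinity and large-data scattering for the repulsive Vlasov–Poisson system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every compactly supported classical solution of the three-dimensional repulsive Vlasov–Poisson system decays at the sharp rates $|E|\lesssim t^{-2}$, $\rho\lesssim t^{-3}$ and exhibits modified scattering, outside a compact set of asymptotic velocities of Hausdorff dimension less than two. No smallness or symmetry is assumed. For axisymmetric data the exceptional set carries no mass, so modified scattering holds in $L^1$ for data of any size. We also prove large-data modified scattering for the planar system with a repulsive harmonic potential.

## 1. Introduction

Consider

$$\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=-\nabla\phi,\qquad \phi=|x|^{-1}*\rho,\qquad \rho=\int f\,dv, \tag{VP}$$

with initial datum $0\le f_0\in C^1_c(\mathbb R^3\times\mathbb R^3)$. The solution is global [Pf, LP, Sc]. A long-standing question is whether large solutions behave like small ones as $t\to\infty$.

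### Known results

- For small data, $|E|\lesssim t^{-2}$ and $\rho\lesssim t^{-3}$ [BD], and $f$ converges along logarithmically corrected free trajectories [CK, IPWW, FOPW].
- For large data, these conclusions are known under spherical symmetry [Ho, Pa1], or assuming that $\|E\|_\infty$ decays like a power better than $t^{-5/3}$ [Pa2].
- For general data, Illner–Rein [IR] and Perthame [Pe] proved the averaged estimate (2.2) below. The best pointwise result is the recent theorem of Wang [W3]: $|v-x/t|\lesssim(\log t)^{-3/2}$ on the support of $f$. It gives logarithmic decay of $\|\rho\|_\infty$, and decay of $\|E\|_\infty$ like $t^{-1/3}$ up to logarithms.
- With the external potential $-|x|^2/2$, modified scattering is known for small data in the plane [BVV, HK], and for large data on the line [Hu].

### New results

A *particle* is a point $z\in\operatorname{supp}f_0$, with characteristic $(X,V)(t,z)$. *Mass* refers to the measure $f_0\,dz$.

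**Theorem 1 (arbitrary data).** *Let $0\le f_0\in C^1_c(\mathbb R^6)$.*

*(a) Every particle has an asymptotic velocity $v_\infty$, and for $t\ge1$*

$$|V-X/t|+|V-v_\infty|\le Ct^{-1/500},\qquad \|\rho(t)\|_\infty\le Ct^{-3/500}.$$

*Let $m_\infty$ be the image of the mass under $v_\infty$, and put $E_\infty=\frac{v}{|v|^3}*m_\infty$.*

*(b) There is a compact set $\Sigma\subset\mathbb R^3$ with $\dim_H\Sigma<2$, and a continuous function $f_\infty$ on $\mathbb R^3\times(\mathbb R^3\setminus\Sigma)$, such that*

$$t^2E(t,tv)\to E_\infty(v),\qquad t^3\rho(t,tv)\to\int f_\infty(x,v)\,dx,$$

$$f\big(t,\;x+tv-E_\infty(v)\log t,\;v\big)\to f_\infty(x,v). \tag{1.1}$$

*The limits are uniform for $x\in\mathbb R^3$ and $v$ in compact subsets of $\mathbb R^3\setminus\Sigma$.*

*(c) The limit (1.1) holds in $L^1(\mathbb R^6)$ if and only if $m_\infty$ is absolutely continuous.*

**Theorem 2 (axisymmetric data).** *Suppose also that $f_0(Ox,Ov)=f_0(x,v)$ for all rotations $O$ about an axis. Then $\Sigma$ can be taken inside that axis, and (1.1) holds in $L^r(\mathbb R^6)$ for every $1\le r<\infty$.*

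**Theorem 3 (harmonic potential).** *Let $0\le f_0\in C^1_c(\mathbb R^2\times\mathbb R^2)$. The solution of*

$$\partial_sf+v\cdot\nabla_xf+(x+E)\cdot\nabla_vf=0,\qquad E=\tfrac{x}{|x|^2}*\rho,$$

*is global, with $\|E\|_\infty\lesssim e^{-s}$ and $\|\rho\|_\infty\lesssim e^{-2s}$. There are $E_\infty\in C(\mathbb R^2)$ and $f_\infty\in C_c(\mathbb R^4)$ such that, uniformly as $s\to\infty$,*

$$e^sE(s,e^sq)\to E_\infty(q),\qquad f\big(s,\;e^sq,\;e^sq+e^{-s}(u+sE_\infty(q))\big)\to f_\infty(q,u).$$

Theorem 3 removes the smallness assumption of Huang and Kwon [HK] in the plasma case, for compactly supported data.

We do not prove that $\Sigma$ is empty. Without symmetry, we also do not exclude that it carries mass. The numerical exponents are not optimized.

### Method and credit

The scheme is modelled on Caffarelli–Kohn–Nirenberg [CKN], with $t=\infty$ as the singular time. Under the scaling that preserves $\|f\|_\infty$, time multiplied by energy scales like velocity squared. Estimate (2.2) therefore gives scale-invariant bounds near every asymptotic velocity outside a two-dimensional set. The main new ingredient, Proposition 3.1, turns such bounds into a local velocity bound with a power gain, which can be iterated.

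We use the lens or pseudoconformal variables of [FOPW, HK], the fly-by idea of [Pf, Sc], and Serre's compensated integrability and Coulomb stress tensor [Se1, Se2]. Wang used Serre's inequality to bound $\rho$ in $L^2_{t,x}$ [W1], and used the particle energy with its self-consistent potential [W2, W3]. Katriadakis [Ka] and Wang [W3] applied Serre's inequality to parts of the plasma.

## 2. Preliminaries

Constants may depend on $f_0$. Balls are closed, and a *dyadic time* is $T\in\{1,2,4,\dots\}$.

For $t\ge1$ put $q=X/t$, $p=tV-X$ and $w=p/t$. Then $dq\,dp=dx\,dv$, and with $d=3$,

$$\dot q=\frac p{t^2},\qquad \dot p=\frac{\mathcal E(t,q)}t,\qquad \mathcal E=\frac q{|q|^d}*\sigma,\qquad \sigma=\int f\,dp. \tag{2.1}$$

Here $\mathcal E(t,q)=t^2E(t,tq)$ and $\sigma(t,q)=t^3\rho(t,tq)$. Write $m_t=\sigma(t)\,dq$, and define

$$\mu_t(B)=\int_{\{q(t,z)\in B\}}\big(1+t|w|^2+t\phi(t,X)\big)f_0\,dz.$$

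The estimate of [IR, Pe] is

$$\sup_{t\ge1}\mu_t(\mathbb R^3)<\infty. \tag{2.2}$$

We also use Rein's bound $|V|\lesssim t^{2/3}$ [Re], and the elementary inequality

$$|x|^{1-d}*\sigma\lesssim\|\sigma\|_1^{1/d}\|\sigma\|_\infty^{1-1/d}\qquad\text{in }\mathbb R^d. \tag{2.3}$$

Serre's theorem [Se1, Se2] concerns a compactly supported, integrable field $\mathsf A$ of positive semidefinite symmetric $4\times4$ matrices on $\mathbb R^{1+3}$. If its row-wise divergence is a finite measure, then

$$\int(\det\mathsf A)^{1/3}\le C\|\operatorname{Div}\mathsf A\|^{4/3},$$

where $\|\cdot\|$ is total variation. Write $\operatorname{Div}\mathsf A=(D_0,D')$ for the time and space components, and put $\mathsf A[k]=\int(1,v)\otimes(1,v)\,k\,dv$.

**Lemma 2.1.** *If such a field satisfies $\mathsf A\ge\mathsf A[k]$ with $0\le k\le\|f_0\|_\infty$, then for every $\lambda>0$,*

$$\iint\Big(\int k\,dv\Big)^2dx\,dt\lesssim\lambda\big(\|D_0\|+\lambda^{-1}\|D'\|\big)^{4/3}.$$

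*Proof.* Let $\varrho=\int k\,dv>0$, and let $\Gamma$ be the covariance matrix of $k/\varrho$. Then $\det\mathsf A\ge\det\mathsf A[k]=\varrho^4\det\Gamma$. By Chebyshev's inequality, half of the mass of $k$ lies in an ellipsoid of volume $C(\det\Gamma)^{1/2}$. Hence $\det\Gamma\gtrsim\varrho^2$ and $\det\mathsf A\gtrsim\varrho^6$. Apply Serre's theorem to $P\mathsf A(t/\lambda,x)P$, with $P=\operatorname{diag}(\lambda,1,1,1)$. ∎

## 3. The local acceleration estimate

In this section $(t,x,v)$ are rescaled variables. Fix $\eta\in(0,1)$ and let $N\ge N_0(\eta,\|f_0\|_\infty)$. Let

$$I=[0,N/2],\qquad N^{3/4}\le L\le N,\qquad a(t)=(1-t/N)^{-1}.$$

Thus $1\le a\le2$ and $0\le a'\le4/N$.

Let $0\le g\le\|f_0\|_\infty$ be the density of a compact set of particles, transported by a measure-preserving $C^1$ flow

$$\dot x=v,\qquad \dot v=aE+F.$$

Here $E$ and $\phi$ are the Coulomb field and potential of $g$, and $F(t,x)$ is continuous. Assume:

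1. $|v|\le LN^{-1-\eta}$ on $I$, for all particles of $g$;
2. $|F|\le N^{-3/2}$ on $I\times B(0,7L)$;
3. $\iint g\le1$, and $\iint(|v|^2+\phi)g\le1/N$ at $t=0$.

Let $g_j$ be the part of $g$ with $|x(0)|\le jL$.

**Proposition 3.1.** *(a) We have*

$$\sup_I\|v\|^2_{L^{15}(g_2)}\le\|v(0)\|^2_{L^{15}(g_2)}+CN^{-0.19}.$$

*(b) If $\|v(0)\|^2_{L^{15}(g_2)}\le\Lambda N^{-0.19}$, then every particle of $g_1$ satisfies*

$$\sup_I|v|^2\le|v(0)|^2+CN^{-1/200}.$$

*The constants depend only on $\eta$, $\|f_0\|_\infty$ and, in (b), $\Lambda$.*

*Proof.* Let $\rho_j,E_j,\phi_j$ be generated by $g_j$, and put

$$\Psi_j=\partial_t\phi_j=\iint\frac{v'\cdot(x-x')}{|x-x'|^3}\,g_j\,dx'dv',\qquad h_j=\tfrac12|v|^2+a\phi_j.$$

We write $L^2L^r$ for $L^2(I;L^r_x)$. A dot denotes differentiation along trajectories.

All speeds are at most $1$, and particles move by at most $L/10$. Since $L^{-2}\le N^{-3/2}$, for $2\le j\le5$ we have

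$$\dot v=aE_j+O(N^{-3/2})\qquad\text{on }|x|\le(j-\tfrac12)L. \tag{3.1}$$

Consequently, along particles of $g_{j-1}$,

$$\dot h_j=a\Psi_j+a'\phi_j+O(N^{-3/2}|v|). \tag{3.2}$$

### Step 1. Local energy

Let $\zeta$ be a cutoff equal to $1$ on $B(0,6L)$, supported in $B(0,7L)$, with $|\nabla\zeta|\le2/L$. Put $\chi=\zeta^n$ with $n=\lceil1/\eta\rceil$, and $e=\frac12\iint\chi(|v|^2+a\phi)g$. Differentiating and symmetrizing,

$$\begin{aligned}\dot e={}&\tfrac12\iint(v\cdot\nabla\chi)(|v|^2+a\phi)g+\iint\chi\,(v\cdot F+\tfrac12a'\phi)g\\&+\frac a4\iint\!\!\iint\big(\chi(x)-\chi(x')\big)\frac{(v+v')\cdot(x-x')}{|x-x'|^3}\,gg'.\end{aligned}$$

By assumption 1, the first and last terms are bounded by

$$CN^{-1-\eta}\iint\zeta^{n-1}(|v|^2+\phi)g.$$

Now $N^{-\eta}\zeta^{n-1}\le\zeta^n+N^{-1}$ and $|v|^2+\phi\lesssim1$. Also $|v\cdot F|\le|v|^2/N+N|F|^2$. Hence $\dot e\lesssim e/N+N^{-2}$, and $e\lesssim1/N$ on $I$.

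Kinetic interpolation gives $\|\rho_5\|_{5/3}\lesssim N^{-3/5}$, and $\|\phi_5\|_\infty\lesssim\|\rho_5\|_1^{1/6}\|\rho_5\|_{5/3}^{5/6}$. Thus, on $I$,

$$\iint(|v|^2+\phi_5)g_5\lesssim N^{-1},\qquad \|\phi_5\|_\infty\lesssim N^{-1/2}. \tag{3.3}$$

### Step 2. A space-time bound

The Coulomb stress

$$\Pi(x)=\frac12\int_0^1\!\!\int\rho_5(x+(1-s)y)\,\rho_5(x-sy)\,\frac{y\otimes y}{|y|^3}\,dy\,ds$$

is positive semidefinite. It satisfies $\operatorname{div}\Pi=-\rho_5E_5$ and $\int\operatorname{tr}\Pi=\frac12\int\rho_5\phi_5$. By (3.1), the tensor $\mathsf A=\mathsf A[g_5]+\operatorname{diag}(0,a\Pi)$ has divergence $(0,O(N^{-3/2})\rho_5)$ on $B(0,4.5L)$.

Put $\ell=N^{5/9}$ and $\lambda=\ell/N=N^{-4/9}$. Cover $B(0,4.1L)$ by grid cubes of side $\ell$. Let $\chi_i$ be a cutoff equal to $1$ on the $i$-th cube, supported in its double, with $|\nabla\chi_i|\lesssim1/\ell$.

Let $\pi$ be the average of $\delta_0$, $\delta_{N/2}$ and normalized Lebesgue measure on $I$. Integrate $\rho_5$, respectively $\int|v|^2g_5\,dv+\operatorname{tr}\Pi$, over the doubled cube, and call the $\pi$-averages $M_i$ and $e_i$. By (3.3) and Jensen's inequality,

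$$\sum M_i\lesssim1,\qquad \sum M_i^2\lesssim\ell\sup_I\int\rho_5\phi_5\lesssim\lambda,\qquad \sum e_i\lesssim N^{-1}.$$

In particular $\sum M_i^{4/3}\lesssim\lambda^{1/3}$.

The divergence of $1_I\chi_i\mathsf A$ consists of two endpoint terms, the term $\mathsf A\nabla\chi_i$, and the force term. Using $|v|/\lambda\le1+|v|^2/\lambda^2$ and $N^{-1/2}\le\lambda$, we find

$$\|D_0\|+\|D'\|/\lambda\lesssim M_i+e_i/\lambda^2.$$

Lemma 2.1, summed over $i$, gives

$$\int_I\!\int\rho_4^2\lesssim\lambda^{4/3}+\lambda(N\lambda^2)^{-4/3}=2N^{-16/27}.$$

By the Hardy–Littlewood–Sobolev inequality,

$$\|\rho_4\|_{L^2L^2}+\|E_4\|_{L^2L^6}\lesssim N^{-8/27}. \tag{3.4}$$

We will pair this with the Hölder inequality

$$\|\varrho\|_{L^2L^{6/5}}\le N^{1/3}\|\varrho\|_{L^\infty L^1}^{2/3}\|\varrho\|_{L^2L^2}^{1/3}. \tag{3.5}$$

### Step 3. Velocity tails

Let $\gamma$ be $g_2$ or $g_3$, let $n\in\{2,15\}$, and suppose $\sup_I\iint|v|^n\gamma\le\mathfrak m$ with $\mathfrak m>0$. Put $M_W=\mathfrak mW^{-n}$ and $\rho^W=\int_{|v|\ge W}\gamma\,dv$. We claim that

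$$\|\rho^W\|_{L^2L^2}\lesssim N^{1/45}M_W^{3/5},\qquad \|\rho^W\|_{L^2L^{6/5}}\lesssim N^{46/135}M_W^{13/15}. \tag{3.6}$$

Let $S_W=\|\rho^W\|_{L^2L^2}^2$. It is bounded by (3.4) and vanishes for $W>1$. So $Z=\sup_WS_WM_W^{-6/5}$ is finite, and only $W\le1$ with $M_W\le1$ need be considered. By (3.1), (3.4) and (3.5),

$$\mathcal F:=\int_I\iint_{|v|\ge W/2}|\dot v|\,\gamma\lesssim N^{1/27}M_W^{2/3}S_{W/2}^{1/6}+M_W.$$

Split $I$ into at most $1+\mathcal F/(WM_W)$ intervals $J$, each contributing at most $WM_W$ to $\mathcal F$. Let $k=\chi(|v|/W)\gamma$, where $\chi$ is a smooth cutoff equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$.

For $1_J\mathsf A[k]$ we have $\|D_0\|+\|D'\|/W\lesssim M_W$. Apply Lemma 2.1 with $\lambda=W$ and sum over $J$:

$$S_W\lesssim M_W^{1/3}(WM_W+\mathcal F)\lesssim M_W^{4/3}+N^{1/27}M_WS_{W/2}^{1/6}.$$

Thus $Z\lesssim1+N^{1/27}Z^{1/6}$, so $Z\lesssim N^{2/45}$. With (3.5), this proves (3.6).

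Take $\gamma=g_3$, $n=2$ and $\mathfrak m=C/N$. Summing over dyadic $W$,

$$\|\Psi_3\|_{L^2L^6}\lesssim\Big\|\int|v|g_3\,dv\Big\|_{L^2L^2}\lesssim\sum_WW\min\big(N^{-8/27},N^{-26/45}W^{-6/5}\big)\lesssim N^{-43/81}. \tag{3.7}$$

### Step 4. Proof of (a)

From now on write $h=h_3$, and let $\mathfrak h=\sup_I\|h\|_{L^{15/2}(g_2)}$. We may assume $\mathfrak h\ge N^{-0.19}$. By (3.3),

$$h^{13/2}\lesssim|v|^{13}1_{\{|v|\ge N^{-1/4}\}}+N^{-13/4}.$$

Use (3.6) with $\gamma=g_2$, $n=15$ and $\mathfrak m=C\mathfrak h^{15/2}$, on each of the $O(\log N)$ dyadic levels. The powers of $W$ cancel, so

$$\Big\|\int h^{13/2}g_2\,dv\Big\|_{L^2L^{6/5}}\lesssim N^{46/135}\,\mathfrak h^{13/2}\log N.$$

By (3.2) and (3.3), $|\dot h|\lesssim|\Psi_3|+N^{-3/2}$ on $g_2$. Integrating the derivative of $\iint h^{15/2}g_2$ and using (3.7),

$$\mathfrak h^{15/2}\le\mathfrak h^{13/2}\Big(\|h(0)\|_{L^{15/2}(g_2)}+CN^{-77/405}\log N\Big).$$

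Since $77/405>0.19$ and $h=\frac12|v|^2+O(N^{-1/2})$, part (a) follows.

### Step 5. Proof of (b)

Put $\nu=N^{-1/400}$. Let $(X,V)$ be a particle of $g_1$, and let $J\subset I$ be an interval on which $|V|\ge\nu$. We show that

$$\int_J|\Psi_2(t,X)|\,dt\lesssim\nu^2. \tag{3.8}$$

This implies (b): integrate (3.2) for $h_2$ from the last time at which $|V|\le\nu$, or from $0$ if there is none, and use (3.3).

Define the finite quantity

$$Q=1+\int_J\iint\frac{g_2}{|x-X|^2}.$$

By (3.1), $\int_J|\dot V|\lesssim Q$.

*Decomposition.* Let $M(W)=\sup_I\iint_{\sqrt h\ge W/2}g_2$. By (3.3) and part (a), $\iint hg_2\lesssim N^{-1}$ and $\iint h^{15/2}g_2\lesssim N^{-57/40}$. Hence

$$W^nM(W)\lesssim N^{-1-(n-2)\kappa}\quad(2\le n\le15),\qquad \kappa=\tfrac{17}{520}. \tag{3.9}$$

Let $W_j=2^jN^{-1/3}$ for $0\le j\le j_*$, where $\nu/40<W_{j_*}\le\nu/20$. Take a smooth nonincreasing $\omega$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With $\omega_j=\omega(\sqrt h/W_j)$, split $g_2$ into

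$$k_0=\omega_0g_2,\qquad k_j=(\omega_j-\omega_{j-1})g_2\quad(1\le j\le j_*),\qquad k_*=(1-\omega_{j_*})g_2.$$

Let $\mathcal I_j$ and $\mathcal I_*$ be their contributions to $Q$. The mass of $k_j$ is at most $\bar M_j$, where $\bar M_0=1$ and $\bar M_j=M(W_j)$ for $j\ge1$.

By (3.2), $|\dot\omega_j|\lesssim(N^{-1}+W_j^{-2}|\Psi_3|)1_{\{\sqrt h\ge W_j\}}$. So (3.4), (3.5) and (3.7) give

$$\int_I\iint|\dot k_j|\lesssim M(W_j)+N^{-8/27}W_j^{-2}M(W_j)^{2/3}=:G_j. \tag{3.10}$$

Likewise $\int_I\iint|\dot k_*|\lesssim G_{j_*}$.

For any of these pieces $k$, any interval $J'\subset I$, and any $C^1$ function $b$ with $|b|\le2$ on the particles, integration by parts gives

$$\int_{J'}\iint\dot b\,k\lesssim\sup_I\iint k+\int_{J'}\iint|\dot k|. \tag{3.11}$$

*Slow sources.* On the support of $k_j$ we have $|v|\le3W_j\le\nu/4$. Split $J$ into $O(Q/\nu)$ intervals on which $V$ varies by at most $\nu/4$. On each there is a unit vector $\mathbf e$ with $\mathbf e\cdot(V-v)\ge\nu/2$.

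For $\ell>0$, the function $b=\arctan(\mathbf e\cdot(X-x)/\ell)$ therefore satisfies $\dot b\ge\frac\nu{4\ell}1_{\{|x-X|\le\ell\}}$. By (3.11) and the boundedness of $g$,

$$\int_J\iint_{|x-X|\le\ell}k_j\lesssim\min\Big(NW_j^3\ell^3,\ \frac\ell\nu\Big(\frac Q\nu\bar M_j+G_j\Big)\Big).$$

Multiply by $\ell^{-2}$ and sum over $\ell\in2^{\mathbb Z}$. This gives

$$\mathcal I_j^2\lesssim\nu^{-2}\Big(QNW_j^3\bar M_j+N^{19/27}W_jM(W_j)^{2/3}\Big).$$

Now use $W_j\ge N^{-1/3}$ and (3.9), first with $n=3,2$ and then with $n=5,\frac92$:

$$\mathcal I_j^2\lesssim\nu^{-2}\big(Q+N^{4/27}\big),\qquad W_j^2\mathcal I_j^2\lesssim\nu^{-2}\big(QN^{-3\kappa}+N^{1/27-5\kappa/3}\big). \tag{3.12}$$

*Fast sources.* By (3.3), $|v|\ge\nu/40$ on the support of $k_*$. Note that $N^{-57/40}\nu^{-15}\le N^{-1.38}$. From (3.9), (3.10), and from (3.4) paired with (3.6), we get

$$\sup_I\iint k_*+\int_I\iint\big(|\dot k_*|+|\dot v|k_*\big)\lesssim N^{-1.15}.$$

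Let $\beta(\xi)=\xi/\sqrt{1+|\xi|^2}$. Its Jacobian is positive definite, uniformly so on $|\xi|\le1$. Applying (3.11) to $b=(v-V)\cdot\beta((x-X)/\ell)$ gives

$$\int_J\iint_{|x-X|\le\ell}|v-V|^2k_*\lesssim\ell G,\qquad G:=QN^{-1.15}.$$

Split the velocities at $|v-V|=u$, with $u^5=G/(N\ell^2)$. The mass integral is then bounded by $C(N\ell^3u^3+\ell G/u^2)$. Using also $|v|\le1$,

$$\int_J\iint_{|x-X|\le\ell}k_*\lesssim\min\big(N\ell^3,\ N^{2/5}G^{3/5}\ell^{9/5}\big).$$

Summing as before,

$$\mathcal I_*\lesssim(NG)^{1/2}=Q^{1/2}N^{-0.075}. \tag{3.13}$$

*Conclusion.* The first bound in (3.12), together with (3.13), gives

$$Q\lesssim\nu^{-1}(Q^{1/2}+N^{2/27})\log N,\qquad\text{so}\qquad Q\lesssim N^{0.077}.$$

We have $3\kappa>0.098$ and $5\kappa/3-1/27>0.017$. The second bound in (3.12) thus yields $W_j\mathcal I_j\lesssim N^{-0.006}$. Therefore

$$\int_J|\Psi_2(t,X)|\,dt\lesssim\sum_jW_j\mathcal I_j+\mathcal I_*\lesssim N^{-0.006}\log N\lesssim\nu^2.$$

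This is (3.8). ∎

## 4. Rescaling, and proof of Theorem 1(a)

We return to (VP). Fix $y\in\mathbb R^3$, $\eta\in(0,1)$, and real exponents $\theta$ and $\beta\le5/8$. For a dyadic time $T$ put

$$r=T^{-\theta},\qquad b=T^{-\beta},\qquad N=Tb^{3/2},\qquad \mathcal Z_T(j)=\{z:|q(T,z)-y|\le jr\}.$$

Let $\mathcal E^{\rm out}$ be the part of $\mathcal E$ generated by the particles outside $\mathcal Z_T(10)$.

**Lemma 4.1.** *Suppose that, for all dyadic $T\in[T_1,T_*]$ and all $t\in[T,2T]$:*

1. *$N^{-1/4}b\le r\le b$;*
2. *$2|w|\le rN^{-\eta}$ on $\mathcal Z_T(10)$;*
3. *$2|\mathcal E^{\rm out}|\le(N/b)^{1/2}$ on $B(y,7r)$;*
4. *$\mu_T(B(y,10r))\le\min(b^2,b^{3/2})$;*
5. *$\mathcal Z_{2T}(j)\subset\mathcal Z_T(j)$ for $j=1,2$.*

*Then $|w|\le CbN^{-1/400}$ on $\mathcal Z_T(1)$, for the same $T$ and $t$. The constant is independent of $y$ and $T_*$.*

*Proof.* Since $N\ge T^{1/16}$, we may enlarge $T_1$ so that $N\ge N_0$. On $[T,2T]$ set

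$$\hat t=N\Big(1-\frac Tt\Big),\qquad \hat x=\frac{N(q-y)}b,\qquad \hat v=\frac p{Tb},\qquad L=\frac{Nr}b.$$

Let $g$ be the restriction of $f$ to $\mathcal Z_T(10)$, with unchanged values. We have $d\hat x\,d\hat v=b^{-3/2}dx\,dv$, and (2.1) becomes

$$\frac{d\hat x}{d\hat t}=\hat v,\qquad \frac{d\hat v}{d\hat t}=a\hat E+\frac{a\,b^{1/2}}{N^2}\,\mathcal E^{\rm out},\qquad a=\frac tT=\Big(1-\frac{\hat t}N\Big)^{-1},$$

where $\hat E$ is the Coulomb field of $g$. At $\hat t=0$ we have $\hat v=w/b$ and $\hat\phi\le\phi/b^2$. So conditions 1–4 give the assumptions of Section 3.

Put $P_T=\|p(T)\|^2_{L^{15}(\mathcal Z_T(2),\,f_0dz)}$. Proposition 3.1(a) and condition 5 give

$$P_{2T}\le P_T+CT^2b^{11/5}N^{-0.19}.$$

The increment is a positive power of $T$, so $P_T\lesssim T^2b^{11/5}N^{-0.19}$. This is exactly the hypothesis of Proposition 3.1(b). Hence, on $\mathcal Z_T(1)$,

$$|p(t)|^2\le|p(T)|^2+CT^2b^2N^{-1/200}.$$

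This increment is also a positive power of $T$. Sum again, using condition 5. ∎

**Proof of Theorem 1(a).** Suppose $|V|\lesssim t^\alpha$ for all particles, with $0\le\alpha\le2/3$. Then $|q|+|w|\lesssim t^\alpha$.

Take $y=0$, $r=b=T^{\alpha+1/2000}$ and $\eta=10^{-4}$, so that $T\le N\le T^3$. For large $T$ every particle lies in $\mathcal Z_T(1)$, and all five conditions hold. Hence

$$|w|\lesssim t^{\alpha-1/500}.$$

Since $\dot q=w/t$ and $V=q+w$, we get $|V|\lesssim t^{\max(\alpha-1/1000,\,0)}$. Starting from Rein's exponent $2/3$, finitely many steps reach $\alpha=0$. One more step gives $|w|\lesssim t^{-1/500}$.

It follows that $q$ and $V$ converge, at this rate, to a common limit $v_\infty$. Finally, $\rho\lesssim\sup|w|^3$. ∎

## 5. The singular set

Put $\epsilon=10^{-4}$ and $c=10^{-5}$. We say that $H(\theta)$ holds at $y$ on $[1,t_*]$ if all particles satisfy

$$|w(t)|\le Ct^{-c}\max\big(|q(t)-y|,\,t^{-\theta}\big),\qquad 1\le t\le t_*.$$

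Since $\dot q=w/t$, Gronwall's inequality then gives

$$|q(t)-q(s)|\lesssim s^{-c}\max\big(|q(s)-y|,\,s^{-\theta}\big),\qquad 1\le s\le t\le t_*. \tag{5.1}$$

**Lemma 5.1.** *For the system (2.1) with $d\in\{2,3\}$, property $H(9/10)$ implies*

$$m_t(B(y,r))\lesssim r^{8d/9}\quad(r>0),\qquad \int|q-y|^{1-d}\,dm_t(q)\lesssim1,$$

*for $1\le t\le t_*$. The constants depend only on $f_0$ and the constant in $H(9/10)$.*

*Proof.* We may assume that $r$ is small. Let $s=\min(t,r^{-10/9})$. By (5.1), particles in $B(y,r)$ at time $t$ were in $B(y,2r)$ at time $s$. There $H(9/10)$ gives $|p(s)|\lesssim s^{1/10}\le r^{-1/9}$. Their mass is therefore $O(r^d\,r^{-d/9})$. The second bound follows because $8d/9>d-1$. ∎

Call $y$ *$A$-good up to* the dyadic time $T_*$ if

$$\mu_T(B(y,r))\le AT^\epsilon r^2\qquad\text{for all dyadic }T\le T_*\text{ and all }r\ge1/T.$$

**Lemma 5.2.** *If $y$ is $A$-good up to $T_*$, then $H(9/10)$ holds at $y$ on $[1,2T_*]$. Its constant depends only on $f_0$ and $A$.*

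*Proof.* Theorem 1(a) gives $H(1/1000)$. We show that $H(\theta)$ implies $H(\theta+c)$ for $1/1000\le\theta\le9/10$.

Let $T\le T_*$ be a large dyadic time, $r=T^{-\theta}$ and $t\in[T,2T]$. By (5.1), particles of $\mathcal Z_T(10)$ satisfy $|w|\lesssim T^{-c}r$, and particles of $\mathcal Z_T(1)$ stay in $B(y,2r)$. Particles outside $\mathcal Z_T(1)$ satisfy

$$|q(t)-y|\ge(1-CT^{-c})\,|q(T)-y|. \tag{5.2}$$

Since $2^{-\theta}<1$, this gives condition 5 of Lemma 4.1. It also gives, on $B(y,7r)$,

$$|\mathcal E^{\rm out}|\lesssim\int_{|q-y|>10r}\frac{dm_T}{|q-y|^2}\lesssim T^\epsilon\log T.$$

We claim that

$$|w|\lesssim T^{-\theta-2c}\qquad\text{on }\mathcal Z_T(1). \tag{5.3}$$

*Case $\theta\le5/8$.* Take $b=rT^\epsilon\le1$, so that $T^{1/16}\le N\le T$. Goodness gives $\mu_T(B(y,10r))\le100AT^{-\epsilon}b^2$. All conditions of Lemma 4.1 hold for large $T$, with $\eta=c/2$. Thus $|w|\lesssim T^{-\theta+\epsilon-1/6400}$, which implies (5.3).

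*Case $\theta>5/8$.* The particles of $\mathcal Z_T(10)$ have mass $O(T^\epsilon r^2)$ and $q$-density $O((Tr)^3)$. By (2.3), on $B(y,7r)$,

$$|\mathcal E|\lesssim(T^\epsilon r^2)^{1/3}(Tr)^2+T^\epsilon\log T\lesssim T^{1-\theta-1/25}.$$

The last exponent is positive. Integrate $\dot p=\mathcal E/t$ over successive dyadic intervals, using condition 5. This gives $|p|\lesssim T^{1-\theta-1/25}$, which implies (5.3).

For particles of $\mathcal Z_T(1)$, (5.3) gives $H(\theta+c)$. For the others, (5.2) gives $|q(t)-y|\ge r/2$, so $H(\theta)$ already implies the required bound. ∎

Let $\mathcal R$ be the open set of points having a neighbourhood on which $\mathcal E(t,\cdot)$ is bounded uniformly in $t\ge1$. Put $\Sigma=\mathbb R^3\setminus\mathcal R$. It is compact, because all $q(t,z)$ lie in a fixed ball.

**Proposition 5.3.** *Suppose that $\mu_T(B(y,r))\le AT^{\epsilon/2}r^2$ for all dyadic $T$ and all $r\ge1/T$. Then $y\in\mathcal R$.*

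*Proof.* Let $T_0$ be a large dyadic time. Put $T_j=2^jT_0$, $r_0=1/T_0$, and

$$B_j=B\big(y,\tfrac12r_0(1+2^{-j\epsilon/4})\big).$$

The radii of $B_j$ and $B_{j+1}$ differ by $d_j=c_0r_02^{-j\epsilon/4}$, with $c_0>0$ absolute. We prove by induction that every $y'\in B_j$ is $4A$-good up to $T_j$.

For $j=0$, use $B(y',r)\subset B(y,2r)$, valid for $r\ge r_0$.

Assume the claim for $j$, and let $y'\in B_{j+1}$ and $T=T_{j+1}$. Lemmas 5.2 and 5.1 apply at every point of $B_j$ up to time $T$. They show that $1+T|w|^2+T\phi\le C$ for all particles with $q(T)\in B_j$. Here $C$ depends only on $f_0$ and $A$. So for $r\le d_j$,

$$\mu_T(B(y',r))\le Cm_T(B(y',r))\le Cr^{8/3}.$$

For $r>d_j$, the hypothesis at $y$ gives

$$\mu_T(B(y',r))\le AT^{\epsilon/2}(r+r_0)^2\le CAT_0^{-\epsilon/2}\,T^\epsilon r^2.$$

Both bounds are at most $4AT^\epsilon r^2$ if $T_0$ is large, independently of $j$. This closes the induction.

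Every point of $B(y,r_0/2)$ is thus $4A$-good up to every dyadic time. Lemmas 5.2 and 5.1 bound $\mathcal E$ on that ball. ∎

**Corollary 5.4.** $\dim_H\Sigma\le2-\epsilon/2$.

*Proof.* Let $\mathcal B_T$ be the set of $y$ such that $\mu_T(B(y,r))>T^{\epsilon/2}r^2$ for some $r\ge1/T$. If $y$ lies in only finitely many $\mathcal B_T$, then by (2.2) it satisfies the hypothesis of Proposition 5.3 for some $A$. So every point of $\Sigma$ lies in infinitely many $\mathcal B_T$.

By Vitali's lemma and (2.2), $\mathcal B_T$ is covered by balls of radii $5r_i$, with $r_i\ge1/T$ and $\sum r_i^2\lesssim T^{-\epsilon/2}$. For $2-\epsilon/2<s<2$,

$$\sum r_i^s\lesssim T^{2-s-\epsilon/2}.$$

This is summable over dyadic $T$, so $\mathcal H^s(\Sigma)=0$. ∎

## 6. Asymptotics on the regular set

The argument applies to (2.1) with $d\in\{2,3\}$, provided $|w|\lesssim t^{-\delta}$ with $\delta=1/500$. Then $q(t)=q_\infty+O(t^{-\delta})$. All estimates below hold for large $t$, locally uniformly in $\mathcal R$.

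**Convergence of the field.** A particle that is in a given compact subset of $\mathcal R$ at some large time stays in a slightly larger one for all $t\ge t_0$. For such particles,

$$|p|\lesssim\log t,\qquad |q-q_\infty|\lesssim t^{-1}\log t.$$

Hence $\sigma\lesssim\log^dt$ locally in $\mathcal R$.

For $t\le t'\le2t$, estimate $\mathcal E(t',y)-\mathcal E(t,y)$ by splitting the particles according to $|q(t)-y|$:

- those within distance $t^{-1/2}$ contribute $O(t^{-1/2}\log^dt)$;
- those between $t^{-1/2}$ and a small fixed distance contribute $O(t^{-1}\log^{d+2}t)$;
- the rest contribute $O(t^{-\delta})$.

Thus $\mathcal E(t)=\mathcal E_\infty+O(t^{-\delta})$ for a continuous $\mathcal E_\infty$ on $\mathcal R$.

**Trajectories and density.** By the standard potential estimate, $\mathcal E(t)$ is locally log-Lipschitz. The constant is controlled by the mass and a local bound for $\sigma(t)$. So $\mathcal E(t,q(t))=\mathcal E_\infty(q_\infty)+O(t^{-\delta})$, and

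$$p(t)=p_\infty+\mathcal E_\infty(q_\infty)\log t+O(t^{-\delta}),\qquad |p_\infty|\lesssim1. \tag{6.1}$$

All particles at $q$ therefore have $p=\mathcal E(t,q)\log t+O(1)$, which gives $\sigma\lesssim1$.

Consequently $\mathcal E(t)$ is locally log-Lipschitz uniformly in $t$, and so is $\mathcal E_\infty$. Since $m_t\to m_\infty$ weakly, we also get $\mathcal E_\infty=\frac q{|q|^d}*m_\infty$ on $\mathcal R$.

**Injectivity.** The map $\Omega=(q_\infty,p_\infty)$ is continuous on $q_\infty^{-1}(\mathcal R)$. Suppose two particles have the same image, and put $\Delta(t)=\sup_{s\ge t}|p(s)-p'(s)|$. Then $\Delta\to0$ and $|q-q'|\le\Delta/t$. For large $t$,

$$\Delta(t)\le C\int_t^\infty\frac{\log s}{s^2}\,\Delta(s)\log\frac1{\Delta(s)}\,ds.$$

Osgood's lemma gives $\Delta=0$ for large $t$, so the particles coincide.

**Convergence of $f$.** Let $\Omega_t$ be either of the maps

$$z\mapsto\big(q,\;p-\mathcal E_\infty(q)\log t\big),\qquad z\mapsto\big(q+w,\;p-\mathcal E_\infty(q+w)\log t\big).$$

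Each is a measure-preserving homeomorphism from an open subset of phase space onto $\mathcal R\times\mathbb R^d$. By (6.1), $\Omega_t\to\Omega$ locally uniformly on $q_\infty^{-1}(\mathcal R)$.

Put $G=f_0\circ\Omega^{-1}$ on the range of $\Omega$, and $G=0$ elsewhere. Let $t_n\to\infty$ and $\xi_n\to\xi\in\mathcal R\times\mathbb R^d$, and put $z_n=\Omega_{t_n}^{-1}(\xi_n)$. We claim that $f_0(z_n)\to G(\xi)$.

Any limit point $z$ of those $z_n$ that lie in $\operatorname{supp}f_0$ satisfies $\Omega(z)=\xi$. This proves the claim when $G(\xi)=0$.

If $G(\xi)>0$, let $B$ be a small ball around $\Omega^{-1}(\xi)$. By injectivity, $\xi\notin\Omega(\partial B)$. So there is an open ball $U$ around $\xi$ which, for large $n$, meets $\Omega_{t_n}(B)$ and misses $\Omega_{t_n}(\partial B)$. By connectedness, $U\subset\Omega_{t_n}(B)$, so $z_n\in B$ for large $n$. As $B$ is arbitrarily small, the claim follows.

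Hence $G$ is continuous, and $f_0\circ\Omega_t^{-1}\to G$ locally uniformly. By (6.1), the supports are bounded in the second variable when the first lies in a compact subset of $\mathcal R$.

**Proof of Theorem 1(b), (c).** Put $f_\infty(x,v)=G(v,-x)$. The first choice of $\Omega_t$, integrated in the second variable, gives the limit of $t^3\rho(t,tv)$. The second choice gives (1.1), because $q+w=V$. Together with Corollary 5.4, this proves (b).

Since $\Sigma$ is Lebesgue-null, the left side of (1.1) has integral $m_\infty(\mathbb R^3)$. The right side has integral $m_\infty(\mathcal R)$. By Scheffé's lemma, convergence in $L^1$ is equivalent to $m_\infty(\Sigma)=0$. As $m_\infty$ has a density on $\mathcal R$, this is equivalent to absolute continuity. ∎

## 7. Proof of Theorem 2

The solution stays axisymmetric, so the axial component of $X\times V=q\times p$ is conserved. Let $\varrho(q)$ be the distance to the axis, and fix $\varrho_0\in(0,1)$. Constants may depend on $\varrho_0$.

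Where $\varrho\ge\varrho_0$, the azimuthal component of $p$ is bounded. There $\sigma\lesssim\sup|p|^2$.

Let $\mathcal T\subset\{\varrho\ge\varrho_0\}$ be a solid torus of radius at most $\tau\ll\varrho_0$, centred on the circle obtained by rotating a particle position $q$. Integration in the angle turns the kernel $|q-q'|^{-2}$ into at most $C|\xi-\xi'|^{-1}$, where $\xi,\xi'$ are meridian coordinates. By (2.3) with $d=2$, the field of $\mathcal T$ at $q$ is bounded by

$$C\,m_t(\mathcal T)^{1/2}\sup_{\mathcal T}|p|.$$

For two points of $\mathcal T$, the angular average of their inverse distance is at least a constant times $\log(1/\tau)$. So (2.2) gives $m_t(\mathcal T)^2\log(1/\tau)\lesssim1$. The field of $\mathcal T$ at $q$ is therefore bounded by

$$C\big(\log(1/\tau)\big)^{-1/4}\sup_{\mathcal T}|p|. \tag{7.1}$$

Put

$$\psi(z)=\min\big(\varrho_0,\,(\varrho(v_\infty(z))-\varrho_0)_+\big),\qquad P(t)=\sup_z\psi(z)^{1000}|p(t,z)|.$$

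Fix a particle with $\psi>0$ and a large constant $t_0$. For $t\le\max(t_0,\psi^{-1000})$ we have $\psi^{1000}|p|\le C$, since $|p|\lesssim t$.

At later times, Theorem 1(a) gives $|q-v_\infty|\le\psi/8$ for all particles. Take $\mathcal T$ of radius $\tau\psi$ around the fixed particle. It lies in $\{\varrho\ge\varrho_0\}$, and every particle $z'$ in it has $\psi(z')\ge\psi/2$. The mass outside $\mathcal T$ contributes $O((\tau\psi)^{-2})$ to the field. With $\tau$ fixed small enough, (7.1) gives

$$\psi^{1000}|\mathcal E(t,q)|\le\tfrac1{20}P(t)+C.$$

Hence $P(t)\le C+\int_1^t(P(s)/20+C)\,ds/s$, and so $P\lesssim t^{1/20}$.

Thus $|w|\lesssim t^{-19/20}$ whenever $\varrho(v_\infty)\ge2\varrho_0$. Together with Theorem 1(a), this gives $H(9/10)$ uniformly at all $y$ with $\varrho(y)\ge3\varrho_0$. Since $\varrho_0$ is arbitrary, Lemma 5.1 shows that $\Sigma$ lies in the axis.

By (2.2) and lower semicontinuity, $m_\infty$ has finite Coulomb energy. A line has zero Newtonian capacity, so $m_\infty(\Sigma)=0$. Theorem 1(c) gives convergence in $L^1$. Boundedness of $f$ gives convergence in $L^r$ for $r<\infty$. ∎

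## 8. Proof of Theorem 3

We use a variant of the lens transform of [HK]:

$$t=e^{2s},\qquad q=e^{-s}x,\qquad p=\tfrac12e^s(v-x).$$

Then $dx\,dv=4\,dq\,dp$ and $E(s,x)=4e^{-s}\mathcal E(t,q)$. The equation becomes exactly (2.1) with $d=2$, with particles labelled by $(q,p)$ at $t=1$. By the classical theory [UO], to which the smooth coefficients make no difference, the solution continues while $P(t)=\sup_z|p|$ stays finite.

Let

$$\mathcal K=\frac12\iint|p|^2f\,dq\,dp,\qquad \mathcal U=-\frac12\iint\log|q-q'|\,dm_t\,dm_t.$$

From (2.1),

$$\frac d{dt}\Big(\frac{\mathcal K}t+\mathcal U\Big)=-\frac{\mathcal K}{t^2}\le0.$$

Put $R=1+\|q\|_{L^2(m_t)}$. Then $\mathcal U\ge-CR^2$, so $\mathcal K\lesssim tR^2$ and $\dot R\lesssim t^{-3/2}R$. Hence $R$ is bounded.

Since $\mathcal U$ is bounded above, so is $\iint\log_+(1/|q-q'|)\,dm_t\,dm_t$. For small $\tau$, it follows that

$$\sup_{t,y}m_t(B(y,\tau))\lesssim\big(\log(1/\tau)\big)^{-1/2}.$$

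We have $\sigma\lesssim P^2$. Apply (2.3) to the mass within distance $\tau$, with $\tau$ fixed small enough:

$$\|\mathcal E\|_\infty\le CP\big(\log(1/\tau)\big)^{-1/4}+C/\tau\le\tfrac1{20}P+C.$$

Therefore $P\lesssim t^{1/20}$. The solution is global, and $H(9/10)$ holds uniformly at every point. By Lemma 5.1, $\mathcal E$ is bounded, so $\mathcal R=\mathbb R^2$.

Apply Section 6 with the first choice of $\Omega_t$, and put $E_\infty=4\mathcal E_\infty$ and $f_\infty(q,u)=G(q,u/2)$. The bounds and limits are globally uniform, because the $q$-supports are bounded and $\mathcal E=O(1/|q|)$ at infinity. ∎
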